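\documentclass[11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsthm,amsmath,amssymb,esint}

\def\eref#1{(\ref{#1})}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\bE{\mathbf{E}}
\def\bP{\mathbf{P}}
\def\cT{\mathcal{T}}
\def\cB{\mathcal{B}}
\def\diiv{\operatorname{div}}
\def\dist{\operatorname{dist}}
\def\diam{\operatorname{diam}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\theoremstyle{definition}
\newtheorem{Definition}[Theorem]{Definition}

\begin{document}

\title{Super-diffusion without Averaging in Turbulent Transport}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider passive tracers in steady incompressible flows with infinitely many scales, in any dimension $d\geq 2$. We prove that super-diffusion requires no separation between the scales, no small parameter, no symmetry and no bound on the local Peclet numbers. If the velocity fluctuates in every direction at every large scale, then the heat kernel decays at least like $t^{-d/2-\sigma}$ with $\sigma>0$, and tracers released at arbitrary points separate to a distance $r$ in a mean time $O(r^{2-\nu})$ with $\nu>0$. This covers flows of Owhadi's model whose renormalization core vanishes. The same conclusions hold almost surely for Gaussian flows with a power-law spectrum, for every Hurst exponent $H\in(0,1)$ of the stream matrix. For isotropic flows, quenched super-diffusion was previously known only for small $H$. We also show that these random flows are slower than shear flows by a power of time. The exponents obtained are not sharp.
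\end{abstract}

\section{Introduction}
The subject of this paper is the long time behavior of the equation
\begin{equation}\label{pde}
\partial_t\theta+v\cdot\nabla\theta=\kappa\Delta\theta\qquad\text{in }\R^d,\quad d\geq2,
\end{equation}
where $\kappa>0$ and $v$ is a steady divergence free field whose eddies of size $r\gg1$ have a velocity of order $r^{H-1}$, $0<H<1$. Such a flow is expected to be super-diffusive \cite{BG90}.

Apart from exactly solvable models, the known proofs of this fact for a fixed realization of the flow homogenize one scale after another. They need the renormalized Peclet number to stay under control. Owhadi \cite{Ow04} assumes that it is bounded (his \emph{renormalization core} is stable) and that consecutive scales are far apart. He also shows that the core can vanish. Averaging then breaks down, and the transport in this chaotic regime was left open. Armstrong, Bou-Rabee and Kuusi \cite{ABK26} treat random flows with a continuum of scales, when the law has cubic symmetry and $H$ is small.

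It will be shown here that super-diffusion does not depend on averaging. We never compute an effective conductivity. We build instead a trial flux which is corrected very slightly at each scale. The correction is so weak that the flux stays nearly constant on the cubes of the next scale, yet it removes a fixed fraction of the energy. This improves Nash's bound on the heat kernel by a power of $t$. The method applies to deterministic flows, chaotic or not, and to random flows in the whole range $0<H<1$, in particular to three dimensional Gaussian flows. It does not give the exact exponent predicted in \cite{BG90}.

\section{The Model}
A tracer follows the stochastic differential equation
\begin{equation}\label{sde}
dy_t=\sqrt{2\kappa}\,d\omega_t+v(y_t)\,dt,\qquad v=\nabla\cdot\Gamma,\quad\text{that is}\quad v_i=\sum_j\partial_j\Gamma_{ij}.
\end{equation}
Here $\omega_t$ is a standard Brownian motion and the stream matrix $\Gamma$ is skew-symmetric. We write $\P_x,\E_x$ for the law and the expectation of the tracer started at $x$ in a fixed flow, and $p(t,x,y)$ for its transition density. Following \cite{Ow04}, our main examples are superpositions of skew-symmetric eddies $E^k$:
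\begin{equation}\label{model}
\Gamma(x)=\sum_{k\geq0}\big(\Gamma^k(x)-\Gamma^k(0)\big),\qquad \Gamma^k(x)=\gamma_kE^k(x/R_k),\qquad v^k=\nabla\cdot\Gamma^k .
\end{equation}
The eddies satisfy either {\bf I} or {\bf I$'$} below. We write $\bP,\bE$ for the law and the expectation of a random flow.

\begin{enumerate}
\item[\bf I] \underline{Periodic eddies}. The $E^k$ are $\Z^d$-periodic and $\sup_k\|E^k\|_{C^1}<\infty$.
\item[\bf I$'$] \underline{Random eddies}. The $E^k$ are independent stationary random fields, with
\[\sup_k\bE\|E^k\|^p_{C^2([0,1]^d)}<\infty\qquad\text{for all }p<\infty.\]
There is $m>0$ such that $\bE\big[(e\cdot(\nabla\cdot E^k)(0))^2\big]\geq m^2$ for all large $k$ and all unit vectors $e$.
\item[\bf II] \underline{Scales}. $R_0=1$ and $2\leq\rho_{\min}\leq R_{k+1}/R_k\leq\rho_{\max}<\infty$.
\item[\bf III] \underline{Flow rates}. $\gamma_0=1$ and $1<\gamma_{\min}\leq\gamma_{k+1}/\gamma_k\leq\gamma_{\max}<\rho_{\min}$.
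\end{enumerate}

\begin{Remark}\label{gauss}
Let $v$ be a centered stationary divergence free Gaussian field. Assume that its matrix valued spectral measure $\mathcal E$ has finite moments of all orders and no atom at $0$. Assume also that for some $H\in(0,1)$ and all large $k$,
\begin{equation}\label{spec}
c\,2^{-2k(1-H)}I_d\leq\mathcal E\big(\{2^{-k-1}<|\xi|\leq2^{-k}\}\big)\leq C\,2^{-2k(1-H)}I_d .
\end{equation}
Then {\bf I$'$}, {\bf II}, {\bf III} hold with $R_k=2^k$ and $\gamma_k=R_k^H$. Indeed, let $v^k$ be the part of $v$ carried by the $k$-th shell, all the frequencies $|\xi|>1/2$ being put in $v^0$. Set $\Gamma^k_{ij}=\Delta^{-1}(\partial_jv^k_i-\partial_iv^k_j)$. The resulting $E^k$ are independent and Gaussian, and the variance of each of their derivatives is bounded uniformly in $k$. The Sobolev embedding gives the moment bound. This class contains the isotropic fields of \cite{BG90}, as well as anisotropic ones.
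\end{Remark}

Deterministic eddies which are not separated may cancel each other, so that $\Gamma$ is bounded and the transport is diffusive \cite{BO02}. One more hypothesis is therefore needed in the periodic case.

Fix $h\in(0,1]$. For the model \eref{model} we always take $h=\ln\gamma_{\min}/(2\ln\rho_{\max})$. All cubes have sides parallel to the axes. For a cube $Q$ of side $\ell$ let
\[
[f]_Q:=\sup_{x\neq y\in Q}|f(x)-f(y)|\Big(\frac{\diam Q}{|x-y|}\Big)^h ,
\]
with the operator norm for matrices. Let $\cT(Q)$ be the set of smooth functions $\varphi$, compactly supported in the interior of $Q$, such that $\int\varphi=0$, $\ell|\nabla\varphi|\leq1$ and $\ell^2|\nabla^2\varphi|\leq1$.

\begin{Definition}
Let $A\geq1$. A cube $Q$ of side $\ell$ is $A$-\emph{active} if for every unit vector $e$ there is $\varphi\in\cT(Q)$ such that
\begin{equation}\label{active}
A\,\ell\fint_Q\varphi\;e\cdot v>[\Gamma]_Q+\ell^h .
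\end{equation}
\end{Definition}
In an active cube, each component of the velocity has a fluctuation of wavelength $\ell$ which is, up to the factor $A$, as large as the stream matrix allows.

\begin{enumerate}
\item[\bf IV] \underline{Non-degeneracy}. For some $A$, all sufficiently large cubes are $A$-active.
\end{enumerate}
This hypothesis does not involve $\kappa$ or any cell problem. It will not be assumed for random flows.

\section{A reminder on Nash's estimate and the eddy conductivity}
We write $\|\cdot\|$ for the norm of $L^2(\R^d)$. Our drifts are either continuous and bounded, or locally Lipschitz with at most linear growth. Under {\bf I$'$} the latter holds almost surely, by the Borel--Cantelli lemma. Since $\diiv v=0$, the following facts are classical \cite{Na58}; see \cite{HRR25} for a sharp comparison with the heat equation. One has
\begin{equation}\label{nash}
\int p(t,x,y)\,dy=\int p(t,x,y)\,dx=1,\qquad p(t,x,y)\leq C_d(\kappa t)^{-d/2}.
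\end{equation}
The function $\theta(t)=p(t,x,\cdot)$ is a weak solution of \eref{pde}, and for $0<s<t$
\begin{equation}\label{energy}
\|\theta(t)\|^2+2\kappa\int_s^t\|\nabla\theta\|^2\leq\|\theta(s)\|^2\leq C_d(\kappa s)^{-d/2}.
\end{equation}

In a stationary random flow, the environment seen from the tracer is a stationary process \cite{PS76}. We will also use the following form of this fact. If $f\geq0$ is a random field and the law of $(v,f)$ is invariant under the translations of $r\Z^d$, then
\begin{equation}\label{transport}
\bE\fint_{[0,r)^d}dx\int p(t,x,y)f(y)\,dy=\bE\fint_{[0,r)^d}f .
\end{equation}
To see this, cut the integral in $y$ into translates of $[0,r)^d$, translate each of them back, and use $\int p\,dx=1$.

Finally, the eddy conductivity $\sigma_{\rm sym}$ of a periodic stream matrix satisfies \cite{FP94,No97}
\[
e\cdot\sigma_{\rm sym}^{-1}e=\inf\fint\big(\kappa^{-1}|J|^2+\kappa|\nabla\psi|^2\big).
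\]
The infimum is over periodic $\psi$ and $J$ such that $J-e-\Gamma\nabla\psi$ is divergence free with mean zero. We will not use this formula, but it explains the proof: fast transport follows from a single pair $(\psi,J)$ of small energy.

\section{Main results}
\subsection{Super-diffusion in deterministic flows}
The first theorem does not use the decomposition \eref{model}.

\begin{Theorem}\label{det}
Let $\Gamma$ be a $C^1$ skew-symmetric matrix with bounded gradient which satisfies {\bf IV}. There is $C<\infty$ such that
\begin{equation}\label{hk}
p(t,x,y)\leq C\,t^{-\frac d2-\sigma}\qquad\text{for all }t\geq1\text{ and }x,y\in\R^d,
\end{equation}
with $\sigma=c_d\,h/A^2>0$. In particular this holds under {\bf I}, {\bf II}, {\bf III}, {\bf IV}.
\end{Theorem}

\paragraph{Exit times and separation of tracers.}
Let $\tau(r)$ be the first time at which $|y_t-y_0|\geq r$. For $n\geq2$ tracers driven by the same flow and by independent noises, let $\tau_n(r)$ be the first time at which all their mutual distances are at least $r$.

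\begin{Corollary}\label{cor}
Under the hypotheses of theorem \ref{det}, let $\nu=4\sigma/(d+2\sigma)$. For all $r,t\geq1$ and all starting points,
\begin{equation}\label{times}
\E_x[\tau(r)]\leq Cr^{2-\nu},\qquad\E_{x_1,\dots,x_n}[\tau_n(r)]\leq C_nr^{2-\nu},\qquad\E_x\big|y_t-\E_xy_t\big|^2\geq c\,t^{1+\frac{2\sigma}d}.
\end{equation}
\end{Corollary}

In \cite{Ow04} the exit and separation times are averaged over the starting points, the core is assumed to be stable, and $\rho_{\min}/\gamma_{\max}$ is assumed to be large. In return, the exponent is determined there up to a small error.

\begin{Remark}
Fluctuations in only one direction per cube would not be enough. If $d=2$ and $\Gamma_{12}$ is a function of $|x|$, however strongly it oscillates, then $p(t,0,\cdot)$ is the Gaussian kernel.
\end{Remark}

\subsection{Super-diffusion in random flows}

\begin{Theorem}\label{rand}
Assume {\bf I$'$}, {\bf II}, {\bf III}. There is a deterministic $\sigma>0$, independent of $\kappa$, with the following property. For each $x$ there is a random variable $\mathcal C_x$, with $\bE\,\mathcal C_x^2<\infty$, such that almost surely
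\begin{equation}\label{hkr}
\sup_y\,p(t,x,y)\leq\mathcal C_x\,t^{-\frac d2-\sigma}\qquad\text{for all }t\geq1 .
\end{equation}
For given starting points, the estimates \eref{times} hold almost surely for all $r,t\geq1$, with random constants.
\end{Theorem}

A shear flow with $\gamma_k=R_k^H$ has a mean squared displacement of order $t^{1+H}$ (see \cite{AM90,BO02}). The same order is given by the classical upper bound, which ignores the enhancement of the conductivity (compare \cite{KO02}). Non-degenerate flows are strictly slower.

\begin{Theorem}\label{upper}
Assume {\bf I$'$}, {\bf II}, {\bf III} with $\gamma_k=R_k^H$. There is $\sigma'>0$ such that
\[\bE\,\E_0|y_t|^2\leq Ct^{1+H-\sigma'}\qquad\text{for all }t\geq1.\]
\end{Theorem}

By remark \ref{gauss}, both theorems apply to all Gaussian flows satisfying \eref{spec}, for every $d\geq2$ and every $H\in(0,1)$.

For isotropic Gaussian flows, Bouchaud and Georges \cite{BG90} predict a variance of order $t^{2/(2-H)}$. Komorowski and Olla \cite{KO02} obtained super-diffusive bounds after averaging over the flow and over time. The critical case $H=0$, where the correction is logarithmic, is treated in \cite{TV12,CHT22,CMOW25,ABK24}. Armstrong, Bou-Rabee and Kuusi \cite{ABK26} prove the prediction in the quenched sense, with much finer information than ours, when $H$ is small and the eddies have cubic symmetry and a finite range of dependence. To our knowledge, theorem \ref{rand} is the first quenched super-diffusive estimate for isotropic Gaussian flows outside that perturbative regime.

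\subsection{Non-degeneracy and viscosity implosion}
Call a flow satisfying {\bf I} \emph{self-similar} if $E^k=E$, $R_k=\rho^k$ and $\gamma_k=\gamma^k$, where $\rho\geq2$ is an integer and $1<\gamma<\rho$.

\begin{Proposition}\label{check}
\begin{enumerate}
\item A self-similar flow satisfies {\bf IV} if and only if there is no $e\neq0$ for which $e\cdot v$ is $\Z^d$-periodic.
\item Assume {\bf I}, {\bf II}, {\bf III}. Suppose that the $E^k$ are trigonometric polynomials with frequencies $n\in\Z^d$, $|n|<2$, and that $\int_{[0,1]^d}(e\cdot(\nabla\cdot E^k))^2\geq m^2>0$ for all $k$ and all unit vectors $e$. Then {\bf IV} holds.
\end{enumerate}
\end{Proposition}

Thus a self-similar flow is super-diffusive unless its large scales cancel exactly in some component. The second statement covers cellular and ABC eddies for all admissible ratios, integer or not.

Consider now a self-similar flow whose eddy vanishes on $[0,1]^d\setminus[\delta,1-\delta]^d$. Owhadi \cite{Ow04} proved that its renormalization core vanishes exponentially fast once $\gamma$ exceeds a finite threshold, a transition he called \emph{viscosity implosion}. Super-diffusion survives this transition, but its exponent is no longer dictated by the power law.

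\begin{Proposition}\label{impl}
\begin{enumerate}
\item Such a flow satisfies {\bf IV} if $\rho\geq1/\delta$ and the values of $\nabla\cdot E$ span $\R^d$.
\item For all $d\geq2$, $H\in(0,1)$ and $\vartheta>0$, there is such a flow satisfying {\bf IV}, with $\gamma=\rho^H$, whose exit time $\tau_{B(0,r)}$ from $B(0,r)$ satisfies
\[\fint_{B(0,r)}\E_x[\tau_{B(0,r)}]\,dx\geq c\,r^{2-\vartheta}\qquad\text{for all }r\geq1.\]
\end{enumerate}
\end{Proposition}
In particular, the exponent in \eref{hk} cannot be bounded from below in terms of $d$ and $H$ alone.

\section{Proofs}
The constants $c,C$ may depend on $d$, on $\kappa$ and on the constants in the hypotheses. Dyadic cubes are the cubes $2^n(z+[0,1)^d)$, $z\in\Z^d$. Once $A$ is fixed, $n_N(x)$ denotes the number of $A$-active dyadic cubes which contain $x$ and have their side in $[2^{N/2},2^N]$.

\subsection{Construction of the trial flux}
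The construction below resembles a Riesz product with small coefficients. Approximate correctors are also built scale by scale in \cite{CMOW25}, where the steps are small because the coupling is weak. Here we choose the size of the steps freely. Set
\[B:=(1+\sqrt d)A,\qquad\varepsilon_0:=\frac h{160B^2}.\]

\begin{Proposition}\label{flux}
Let $\Gamma$ be any $C^1$ skew-symmetric matrix and let $0<\varepsilon\leq\varepsilon_0$. Let $Q$ be a dyadic cube of side $r=2^N\geq1$ and $e$ a unit vector. There are a vector field $J$ on $Q$ and a smooth function $\psi$, with mean zero and compact support in the interior of $Q$, such that
\begin{equation}\label{identity}
\int_Qe\cdot\nabla\theta=\int_QJ\cdot\nabla\theta+\int_Q\psi\,v\cdot\nabla\theta\qquad\text{for all }\theta\in H^1(Q),
\end{equation}
and
\begin{equation}\label{bounds}
\fint_Q(1-\varepsilon)^{-n_N}|J|^2\leq1,\qquad|J|\leq2\exp(\varepsilon BN),\qquad|\nabla\psi|\leq C(d,h,A)\,r^{-h/4}.
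\end{equation}
\end{Proposition}

\begin{proof}
\emph{One cube.} Let $P$ be an active cube of side $\ell$ and center $z$, and let $\xi\neq0$ be a vector. Take $\varphi$ as in \eref{active} for the direction $\xi/|\xi|$, and put
\[
\psi_P:=\frac{|\xi|^2\,\varphi}{\fint_P\varphi\,\xi\cdot v},\qquad Z_P:=-(\Gamma-\Gamma(z))\nabla\psi_P .
\]
An integration by parts, in which the second derivatives of $\theta$ cancel by skew-symmetry, gives
\begin{equation}\label{ibp}
\int_P\psi_P\,v\cdot\nabla\theta=\int_PZ_P\cdot\nabla\theta
\end{equation}
for smooth $\theta$, hence for $\theta\in H^1(P)$. By \eref{active},
\[
|\nabla\psi_P|\leq\frac{A|\xi|}{[\Gamma]_P+\ell^h},\qquad[\nabla\psi_P]_P\leq\frac{\sqrt d\,A|\xi|}{[\Gamma]_P+\ell^h}.
\]
Also $|\Gamma-\Gamma(z)|\leq[\Gamma]_P$ on $P$. Using these bounds, and \eref{ibp} with $\theta=\xi\cdot x$, we get
\begin{equation}\label{one}
\fint_P\xi\cdot Z_P=|\xi|^2,\qquad|Z_P|\leq B|\xi|,\qquad[Z_P]_P\leq B|\xi|,\qquad|\nabla\psi_P|\leq A|\xi|\ell^{-h}.
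\end{equation}

\emph{The iteration.} Start with $J=e$ and $\psi=0$. For $n=N,N-1,\dots,\lceil N/2\rceil$, consider each dyadic cube $P\subset Q$ of side $2^n$. If $P$ is not active, do nothing. If it is active, take $\xi=\fint_PJ$ and replace $(J,\psi)$ on $P$ by
\[J'=J-\varepsilon Z_P,\qquad\psi'=\psi+\varepsilon\psi_P .\]
By \eref{ibp}, this preserves \eref{identity}.

Let $\delta=1/(20B)$. We claim that after step $n$, on every dyadic cube $P\subset Q$ of side $2^n$,
\begin{equation}\label{flat}
\inf_P|J|>0\qquad\text{and}\qquad[J]_P\leq\delta\inf_P|J| .
\end{equation}
Let $J$ be the field before step $n$, and let $\mu=\inf_P|J|$. Then $\mu>0$ and $[J]_P\leq2^{-h}\delta\mu$. This is trivial if $n=N$, and otherwise it follows from \eref{flat} on the parent of $P$, whose diameter is twice as large. If $P$ is not active, the claim follows.

If $P$ is active, then $|J-\xi|\leq\delta\mu$ on $P$, so that $\mu/2\leq|\xi|\leq2\mu$. By \eref{one},
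\[
[J']_P\leq(2^{-h}\delta+2\varepsilon B)\mu,\qquad\inf_P|J'|\geq(1-2\varepsilon B)\mu,\qquad|J'|\leq(1+2\varepsilon B)|J|.
\]
Since $4\varepsilon B\leq\delta h/2\leq\delta(1-2^{-h})$, this proves \eref{flat}.

\emph{The gain in energy.} On an active cube we have $|J-\xi|\leq2\delta|\xi|$. Hence
\begin{align*}
\fint_P|J'|^2-\fint_P|J|^2&=-2\varepsilon|\xi|^2-2\varepsilon\fint_P(J-\xi)\cdot Z_P+\varepsilon^2\fint_P|Z_P|^2\\
&\leq-\varepsilon|\xi|^2(2-4\delta B-\varepsilon B^2)\leq-\tfrac32\varepsilon|\xi|^2\leq-\varepsilon\fint_P|J|^2 .
\end{align*}
The number of active cubes met before step $n$ is constant on $P$. So the integral of $|J|^2$, weighted by a factor $(1-\varepsilon)^{-1}$ for each active cube already met, does not increase. This is the first bound in \eref{bounds}.

There are at most $N/2+1$ steps, so $|J|\leq(1+2\varepsilon B)^{N/2+1}\leq2\exp(\varepsilon BN)$ at all stages. Finally \eref{one} gives
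\[|\nabla\psi|\leq2\varepsilon A\exp(\varepsilon BN)\sum_{n\geq N/2}2^{-nh}\leq Cr^{-h/4},\]
because $\varepsilon B\leq h/160$.
\end{proof}

\subsection{Active cubes of a random flow}
Assume {\bf II} and {\bf III}. Define $q\in(0,1)$ by $q^4=\max(\gamma_{\min}^{-1/2},\gamma_{\max}/\rho_{\min})$, and let $Y_j(Q)$ be the supremum of $|E^j|+|\nabla E^j|$ on $R_j^{-1}Q$. If the side $\ell$ of $Q$ is comparable to $R_k$, then
\begin{equation}\label{holder}
[\Gamma^j]_Q\leq C\gamma_k\,q^{4|j-k|}\,Y_j(Q),\qquad\ell^h\leq C\gamma_k .
\end{equation}
For $j>k$ this follows from the bound on $\nabla E^j$. For $j\leq k$ it follows from $|\Gamma^j(x)-\Gamma^j(y)|\leq C\gamma_jY_j(Q)(|x-y|/R_j)^h$ and $\rho_{\max}^h=\gamma_{\min}^{1/2}$.

\begin{Lemma}\label{count}
Assume {\bf I$'$}, {\bf II}, {\bf III}. There are $A\geq1$ and $c_0>0$ such that for all $x$ and $N$,
\begin{equation}\label{ld}
\bP\big[n_N(x)<c_0N\big]\leq C\exp(-c_0N).
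\end{equation}
\end{Lemma}

\begin{proof}
\emph{A test function.} Let $\eta$ be a smooth probability density supported in the unit ball, and $\eta_s=s^{-d}\eta(\cdot/s)$. Let $w=\nabla\cdot E^k$. In $L^2(\bP)$ and uniformly in $k$, we have $\int\eta_sw=w(0)+O(s)$. After an integration by parts, we also have $\int\eta_\Lambda w=O(1/\Lambda)$. Fix $s$ small and $\Lambda$ large, and put $\varphi=\eta_s-\eta_\Lambda$.

For large $k$ and $|e|=1$, the variable $X=\int\varphi\,e\cdot w$ is centered, with $\bE X^2\geq m^2/4$ and $\bE X^4\leq C$. Hence $\bE(X+b)^4\leq C(\bE(X+b)^2)^2$ for every real $b$. The Paley--Zygmund inequality gives $\lambda,c_1>0$, independent of $k$ and $e$, such that
\begin{equation}\label{anti}
\sup_b\bP\big[|X+b|\leq3\lambda\big]\leq1-c_1 .
\end{equation}

\emph{Decoupling the scales.} Fix $x$. Let $Q_k$ be the dyadic cube containing $x$ with side in $[4\Lambda R_k,8\Lambda R_k)$, and let $z_k$ be its center. These cubes increase strictly with $k$. Put
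\[
\varphi_k(y)=R_k^{-d}\varphi\Big(\frac{y-z_k}{R_k}\Big),\qquad V_k^j=\frac{R_k}{\gamma_k}\int\varphi_k\,v^j,\qquad T_j=\sup_kq^{|j-k|}Y_j(Q_k).
\]
The variables $T_j$ and $V^j_k$ depend only on $E^j$, and $e\cdot V_k^k$ has the law of $X$. The cube $R_j^{-1}Q_k$ is covered by $C\rho_{\max}^{d(k-j)_+}$ unit cubes, so
\[\|Y_j(Q_k)\|_{L^p(\bP)}\leq C_p\,\rho_{\max}^{d(k-j)_+/p}.\]
Taking $p\geq2$ with $q\rho_{\max}^{d/p}<1$ and summing over $k$, we get $\bE T_j^2\leq C$. By \eref{holder} and an integration by parts,
\begin{equation}\label{Tj}
\gamma_k^{-1}[\Gamma^j]_{Q_k}+|V_k^j|\leq Cq^{3|j-k|}T_j .
\end{equation}

\emph{Blocks.} Let $M$ be a large integer. The constants $C$ below do not depend on it. A \emph{block} $\cB$ is an interval of $M(2M+1)$ large indices, cut into $M$ windows of length $2M+1$. If $k$ is the center of a window, put $W_k=\sum_{|j-k|\leq M}V^j_k$. Fix an $M^{-4}$-net of the unit sphere with at most $CM^{4d}$ points. We say that $\cB$ is
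\begin{itemize}
\item \emph{rich} if for each $e$ in the net, one of its windows satisfies $|e\cdot W_k|>3\lambda$;
\item \emph{calm} if $T_j\leq M^3q^{-\dist(j,\cB)}$ for all $j\geq0$.
\end{itemize}
The variables $W_k$ of disjoint windows are independent. Conditioning on the other scales of each window and using \eref{anti}, we see that for $M$ large a block fails to be rich with probability at most $CM^{4d}(1-c_1)^M\leq2^{-6}$.

Suppose that $\cB$ is rich and calm, and let $k^*$ be its largest index. Write $V_k=\sum_jV^j_k$. By \eref{Tj}, for the center $k$ of each window,
\[
|W_k|\leq CM^3,\qquad|V_k-W_k|\leq CM^3q^{2M},\qquad[\Gamma]_{Q_{k^*}}\leq CM^3\gamma_{k^*}.
\]
For $M$ large, it follows that every unit vector $e$ satisfies $|e\cdot V_k|\geq\lambda$ for some $k\in\cB$. The ratios $R_{k^*}/R_k$ and $\gamma_{k^*}/\gamma_k$ are bounded in terms of $M$. So a suitable multiple $\tilde\varphi$ of $\varphi_k$ belongs to $\cT(Q_{k^*})$ and satisfies $\ell\fint_{Q_{k^*}}\tilde\varphi\,e\cdot v\geq c_M\gamma_{k^*}$, where $\ell$ is the side of $Q_{k^*}$. Thus $Q_{k^*}$ is $A$-active, for a deterministic $A=A(M)$.

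\emph{Counting.} Take $n$ consecutive blocks. By independence, the probability that at least $n/3$ of them are not rich is at most $2^n2^{-2n}$.

Let $D_j$ be the distance from $j$ to the union of these blocks, and let $S_j$ be the number of them for which $T_j>M^3q^{-\dist(j,\cB)}$. Then $S_j=0$ unless $T_j>M^3q^{-D_j}$. In that case
\[S_j\leq2+\frac{2\ln(T_j/M^3)}{M(2M+1)\ln(1/q)},\]
so that $2^{S_j}\leq4T_j/M^3$ for $M$ large. Since $\bE T_j^2\leq C$, this gives $\bE2^{S_j}\leq1+CM^{-6}q^{D_j}$. The $S_j$ are independent, hence
\[\bE\,2^{\sum_jS_j}\leq\exp(CnM^{-4})\leq2^{n/12}\]
for $M$ large. The number of blocks which are not calm is at most $\sum_jS_j$. It is therefore at least $n/3$ with probability at most $2^{-n/4}$.

Now fix $M$. With probability at least $1-2\cdot2^{-n/4}$, at least $n/3$ of the blocks are rich and calm, and they give distinct active cubes. For $N$ large, the indices $k$ for which the side of $Q_k$ lies in $[2^{N/2},2^N]$ contain $n\geq cN$ consecutive blocks. This proves \eref{ld}.
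\end{proof}

\subsection{Decay of the heat kernel: proof of theorems \ref{det} and \ref{rand}}
\subsubsection{The size of the trial fluxes}
In the deterministic case $n_N\geq N/2$ everywhere for $N$ large, and we take $c_0=1/2$ and $\varepsilon=\varepsilon_0$. In the random case we take $A$ and $c_0$ from lemma \ref{count}, and $\varepsilon=\min(\varepsilon_0,c_0/(4B))$.

For a dyadic cube $Q$ of side $r=2^N$, let $(\psi_{Q,i},J_{Q,i})$ be given by proposition \ref{flux} for the $i$-th basis vector. Let $\beta$ be the function which is equal on each such $Q$ to the number $\beta_Q>0$ defined by
\[
\beta_Q^2=r^{-h/2}+\min\Big(1,\ (1-\varepsilon)^{c_0N}+4\exp(2\varepsilon BN)\fint_Q1_{\{n_N<c_0N\}}\Big).
\]
By \eref{bounds} and \eref{ld}, there is $a\in(0,1)$, independent of $\kappa$, such that
\begin{equation}\label{beta}
\fint_Q\big(|J_{Q,i}|+\kappa|\nabla\psi_{Q,i}|\big)^2\leq C\beta_Q^2,\qquad|\psi_{Q,i}|\leq Cr,\qquad\beta^2\leq2,\qquad\bE\beta^2\leq Cr^{-2a}.
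\end{equation}
In the deterministic case the last bound holds pointwise, with $a=c_dh/A^2$. In the random case the law of $(v,\beta)$ is invariant under $r\Z^d$. The trial fluxes will only be used for a fixed flow, so they need not be chosen measurably.

\subsubsection{Improving Nash's estimate}
Let $\theta(s)=p(s,x,\cdot)$. Fix $t\geq1$ and a length $L$, and put $U=t^{-d/2}$. Define the vector field
\[
F=K*\theta:=-\int_0^{L^2}\nabla e^{u\Delta}\theta\,du,\qquad\text{so that}\qquad\diiv F=\theta-e^{L^2\Delta}\theta .
\]
The function $|K|$ is even and $\|K\|_{L^1}\leq CL$. The matrix $|\xi|^{-2}(1-e^{-L^2|\xi|^2})\,\xi\otimes\xi$ has Hilbert--Schmidt norm at most one. Plancherel's theorem and \eref{pde} therefore give
\begin{equation}\label{F}
\|F\|\leq CL\|\theta\|,\qquad\|\nabla F\|\leq\|\theta\|,\qquad\|\partial_sF\|\leq\kappa\|\nabla\theta\|+\|v\theta\| .
\end{equation}
We will see in \eref{means} that the last bound is almost surely square integrable on $[t,2t]$.

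Let $F_Q$ be the mean of $F$ on $Q$. Since $\theta$ is a probability density, $\int\theta\,e^{L^2\Delta}\theta\leq L^{-d}$. Poincar\'e's inequality on the cubes of side $r$ then yields
\begin{equation}\label{split}
\|\theta\|^2\leq L^{-d}-\int F\cdot\nabla\theta\leq L^{-d}+Cr\|\theta\|\|\nabla\theta\|-\sum_{Q,i}F_{Q,i}\int_Q\partial_i\theta .
\end{equation}
Put $b_{Q,i}(s)=\int_Q\psi_{Q,i}\theta(s)$. By \eref{identity} and \eref{pde}, for almost every $s$,
\begin{equation}\label{grad}
\int_Q\partial_i\theta=\int_Q(J_{Q,i}-\kappa\nabla\psi_{Q,i})\cdot\nabla\theta-b_{Q,i}'(s).
\end{equation}
By \eref{beta}, the first term contributes at most $C\|\beta F\|\|\nabla\theta\|$ to \eref{split}. Since $\psi_{Q,i}$ has mean zero,
\[
|b_{Q,i}|\leq Cr|Q|^{1/2}\min\big(\|\theta\|_{L^2(Q)},\,r\|\nabla\theta\|_{L^2(Q)}\big).
\]
Consequently
\[
\sum_{Q,i}|F_{Q,i}\,b_{Q,i}|\leq CrL\|\theta\|^2,\qquad\sum_{Q,i}|F'_{Q,i}\,b_{Q,i}|\leq Cr^2\|\partial_sF\|\|\nabla\theta\| .
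\]
We integrate \eref{split} over $[t,2t]$, and move the time derivative from $b_{Q,i}$ to $F_{Q,i}$. With \eref{energy} and \eref{F}, this gives
\begin{equation}\label{main}
t\|\theta(2t)\|^2\leq tL^{-d}+CrLU+C\int_t^{2t}\|\nabla\theta\|\Big(r\|\theta\|+\|\beta F\|+r^2\|\nabla\theta\|+r^2\|v\theta\|\Big)ds .
\end{equation}

In the random case, let $\langle\cdot\rangle$ be the average over the flow and over a starting point $x$ uniform in $[0,r)^d$. In the deterministic case, $x$ is arbitrary and the brackets can be ignored. For $s\geq t$ we have $\theta\leq CU$ by \eref{nash}. Thus
\[
\|v\theta\|^2\leq CU\int|v|^2\theta,\qquad\|\beta F\|^2\leq CLU\int\beta^2\,(|K|*\theta)=CLU\int(|K|*\beta^2)\,\theta .
\]
We now use \eref{transport} in the random case, and the pointwise bounds on $v$ and $\beta$ in the deterministic case. This gives
\begin{equation}\label{means}
\big\langle\|v\theta\|^2\big\rangle\leq CU,\qquad\big\langle\|\beta F\|^2\big\rangle\leq CL^2r^{-2a}U .
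\end{equation}
By \eref{energy}, $\int_t^{2t}\|\nabla\theta\|^2\leq CU$. The Cauchy--Schwarz inequality in \eref{main} yields
\[
\big\langle\|\theta(2t)\|^2\big\rangle\leq L^{-d}+CU\Big(\frac{rL}t+\frac{r^2}{\sqrt t}+\frac{Lr^{-a}}{\sqrt t}\Big).
\]
Choose $r=2^N\in[t^{1/8},2t^{1/8})$ and $L=t^{1/2}r^{a/2}$. Each term is then at most $CUr^{-a/2}$, so that
\begin{equation}\label{L2}
\big\langle\|p(t,x,\cdot)\|^2\big\rangle\leq Ct^{-\frac d2-\frac a{16}}\qquad\text{for }t\geq1 .
\end{equation}

\subsubsection{Conclusion}
The Chapman--Kolmogorov equation and \eref{nash} give
\begin{equation}\label{ck}
p(2t,x,y)\leq\|p(t,x,\cdot)\|\,\|p(t,\cdot,y)\|\leq Ct^{-d/4}\|p(t,x,\cdot)\| .
\end{equation}
Together with \eref{L2}, this proves theorem \ref{det}.

In the random case, the law of $\|p(t,x,\cdot)\|$ does not depend on $x$. So \eref{L2} holds for each fixed $x$, with $\bE$ in place of the brackets. The variable
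\[G_x=\sum_{j\geq0}2^{j(\frac d2+\frac a{32})}\|p(2^j,x,\cdot)\|^2\]
is therefore integrable. Since $\|p(t,x,\cdot)\|$ does not increase with $t$, we get $\|p(t,x,\cdot)\|^2\leq CG_xt^{-d/2-a/32}$ for all $t\geq1$. By \eref{ck}, this proves \eref{hkr} with $\sigma=a/64$ and $\mathcal C_x=C(1+G_x^{1/2})$.

It remains to deduce \eref{times}, in both cases. The bound on $p$ gives
\[\sup_z\P_x\big[|y_t-z|\leq r\big]\leq\mathcal C\,r^dt^{-\frac d2-\sigma}\qquad\text{for }t\geq1,\]
where $\mathcal C$ is a constant or a finite random variable. The same bound holds for $\P_x[\tau(r)>t]$. With a larger constant it holds for the probability of $\{\tau_n(r)>t\}$: take a union bound over the pairs of tracers, and condition on one tracer of each pair. Since $d/2+\sigma>1$, we can integrate in $t$:
\[\int_0^\infty\min\big(1,r^dt^{-\frac d2-\sigma}\big)\,dt=Cr^{2-\nu}.\]
This gives the first two estimates. Finally, a probability density bounded by $D$ has variance at least $c_dD^{-2/d}$, which gives the third. This proves corollary \ref{cor} and completes the proof of theorem \ref{rand}. \qed

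\subsection{The upper bound: proof of theorem \ref{upper}}
In this subsection $\|\cdot\|_p$ is the $L^p$ norm for the measure $\bE\fint_Q$, where $Q=[0,r)^d$ and $r=2^N$. Fix a coordinate $i$ and $L\geq1$. Let $F$ be the $i$-th row of the stationary field $\sum_{R_k\leq L}\Gamma^k$, and let $f=\diiv F$. Then
\[\|F\|_4\leq CL^H,\qquad\|\nabla F\|_4\leq C,\qquad\|v_i-f\|_2\leq CL^{H-1}.\]
Put $w(s,x)=\E_x\int_0^sf(y_u)\,du$. The stationarity of the environment process gives
\begin{equation}\label{msd}
\bE\,\E_0[y_{t,i}^2]\leq C(t+t^2L^{2H-2}+I),\qquad I:=\bE\,\E_0\Big(\int_0^tf(y_s)\,ds\Big)^2=2\int_0^t\bE[fw]\,ds .
\end{equation}

The field $w$ is stationary in $x$. It solves $\partial_sw=\kappa\Delta w+v\cdot\nabla w+f$ with $w(0)=0$, and
\begin{equation}\label{statenergy}
\|w(t)\|_2^2+2\kappa\int_0^t\|\nabla w\|_2^2\,ds=I=-2\int_0^t\bE[F\cdot\nabla w]\,ds .
\end{equation}
To obtain the first equality, replace $f$ by a bounded truncation, test the equation with $\chi^2w$ for a cutoff function $\chi$, and take expectations. Young's inequality shows that $\nabla w$ is square integrable. The terms containing $\chi\nabla\chi$ then vanish by stationarity. The same identity, applied to the difference of two truncations, allows one to remove the truncation. The second equality is an integration by parts for stationary fields.

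Let $b_j(s)=\int_Q\psi_{Q,j}w(s)$. As in \eref{grad},
\[
\int_Q\partial_jw=\int_Q(J_{Q,j}+\kappa\nabla\psi_{Q,j})\cdot\nabla w+b_j'(s)-\int_Q\psi_{Q,j}f .
\]
Write $F=F_Q+(F-F_Q)$ in \eref{statenergy}, and use this identity on the first part. Here $F_Q$ does not depend on time, and $\|F-F_Q\|_2\leq Cr$. By \eref{beta} we obtain
\[
I\leq C\big(r+\|\beta F\|_2\big)\int_0^t\|\nabla w\|_2\,ds+Cr\|F\|_2\big(\|w(t)\|_2+t\|f\|_2\big).
\]
Moreover $\|\beta F\|_2^2\leq\|\beta\|_4^2\|F\|_4^2\leq Cr^{-a}L^{2H}$. By \eref{statenergy}, we have $\int_0^t\|\nabla w\|_2\,ds\leq C\sqrt{tI}$ and $\|w(t)\|_2\leq\sqrt I$. Hence
\[
I\leq C\big(tr^2+tr^{-a}L^{2H}+r^2L^{2H}+trL^H\big).
\]
Choose $r\in[t^{H/4},2t^{H/4})$ and $L=t^{1/2}r^{a/4}$. Up to constants, these four terms are bounded by
\[t^{1+H/2},\qquad t^{1+H}r^{-a/2},\qquad t^{H+5/8},\qquad t^{1+13H/16}.\]
Also $t^2L^{2H-2}=t^{1+H}r^{-a(1-H)/2}$. The theorem now follows from \eref{msd}. \qed

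\subsection{Non-degeneracy and viscosity implosion: proofs}
\begin{proof}[Proof of proposition \ref{check}]
Take $\chi\in C_c^\infty((0,1)^d)$ with $\chi\geq0$ and $\int\chi=1$. For $n\in\Z^d$, $z\in\R^d$ and $\Lambda\geq1$, consider
\[
\alpha_{k,\Lambda}(n,z)=\frac{R_k}{\gamma_k}\int\Lambda^{-d}\chi\Big(\frac{x-z}\Lambda\Big)\exp(-2\pi i\,n\cdot x)\,v(R_kx)\,dx .
\]
The contribution of $v^j$ is at most $C_nq^{4|j-k|}$; for $j<k$ this needs one integration by parts. We may therefore let $\Lambda\to\infty$ term by term, and the following limits are uniform in $k$ and $z$.
\begin{itemize}
\item In both cases the limit is $0$ for $n=0$.
\item In the first case, let $w=\nabla\cdot E$. For $n\notin\rho\Z^d$ the limit is $\alpha(n)=\sum_{l\geq0}(\gamma/\rho)^l\,\hat w(\rho^ln)$.
\item In the second case, for $1\leq|n|\leq\sqrt3$ the limit is the $n$-th Fourier coefficient of $\nabla\cdot E^k$. Indeed, the rescaled frequencies of the other scales have modulus at most $\sqrt3/2$ or at least $2$.
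\end{itemize}

Suppose that there are $m'>0$ and a finite set of these nonzero frequencies such that, for all $k$ and all unit $e$, one of the corresponding limits $\alpha$ satisfies $|e\cdot\alpha|\geq m'$. Fix $\Lambda$ large. Given a cube $Q$ of side $\ell\geq\Lambda$, choose $k$ with $\Lambda R_k\leq\ell<\Lambda R_{k+1}$, and $z$ with $R_k(z+(0,\Lambda)^d)\subset Q$.

Subtract from the exponential a constant of modulus at most one, so that the test function has mean zero. This does not change the limit. A multiple of the real or the imaginary part of the rescaled test function is then a function $\varphi\in\cT(Q)$ with $\ell\fint_Q\varphi\,e\cdot v\geq c\gamma_k$. By \eref{holder}, {\bf IV} follows.

In the second case, the supposition holds by Parseval's identity. In the first case, it holds unless some real $e\neq0$ satisfies $e\cdot\alpha(n)=0$ for all $n\notin\rho\Z^d$. The function $e\cdot v$ is uniformly almost periodic. Its frequencies outside $\Z^d$ are of the form $n/\rho^k$ with $k\geq1$ and $n\notin\rho\Z^d$, and the corresponding coefficient is $(\gamma/\rho)^ke\cdot\alpha(n)$. If all of these vanish, then $e\cdot v$ is $\Z^d$-periodic.

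Conversely, if $e\cdot v$ is periodic, then $\ell|\fint_Q\varphi\,e\cdot v|\leq C$ for all $\varphi\in\cT(Q)$. So \eref{active} fails for large cubes.
\end{proof}

\begin{proof}[Proof of proposition \ref{impl}]
We have $v(x)=(\nabla\cdot E)(x)+(\gamma/\rho)v(x/\rho)$. If $e\cdot v$ is $\Z^d$-periodic, this identity shows that it is $\rho^{-1}\Z^d$-periodic. But $v=0$ on $[0,\delta]^d\supset[0,1/\rho]^d$. Hence $e\cdot v\equiv0$, then $e\cdot(\nabla\cdot E)\equiv0$, and $e=0$. The first statement now follows from proposition \ref{check}.

For the second statement, let $\rho\geq25$ be a large integer and $o=(\frac12,\dots,\frac12)$. Take a smooth periodic $E$ supported in $B(o,1/\rho)+\Z^d$, such that the values of $\nabla\cdot E$ span $\R^d$. By the first statement, {\bf IV} holds. We will build a function of small energy which is constant on every eddy.

Let $\Phi$ be a smooth map which commutes with the translations of $\Z^d$, sends $B(o,2/\rho)$ to the point $o$, and is the identity outside $B(o,3/\rho)+\Z^d$. Taking it radial around $o$, we can arrange that $|\Phi(x)-x|\leq3/\rho$ and $|D\Phi|\leq C_0$, with $C_0$ independent of $\rho$. Put
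\[\Phi_k(x)=\rho^k\Phi(x/\rho^k),\qquad\Psi_k=\Phi_k\circ\dots\circ\Phi_0,\qquad\Psi_{-1}=\mathrm{id}.\]
Then $|\Psi_k(x)-x|\leq3\rho^k/(\rho-1)\leq\rho^k/8$. So $\Psi_{k-1}$ sends a neighborhood of each ball supporting $v^k$ into a ball on which $\Phi_k$ is constant. Therefore $D\Psi_n=0$ on the support of $v^k$ for all $k\leq n$.

In the chain rule for $D\Psi_n(x)$, the $k$-th factor is the identity unless $\dist(x/\rho^k,o+\Z^d)\leq4/\rho$. This condition restricts the first digit after the point, in base $\rho$, of each coordinate of $x/\rho^k$ to at most ten values. When $x$ is uniform in $[-\rho^n,\rho^n)^d$, these digits are independent and uniform for $0\leq k\leq n$. Thus, for $\rho$ large,
\[
\fint_{[-\rho^n,\rho^n)^d}|D\Psi_n|^2\leq\big(1+C_0^2\,10^d\rho^{-d}\big)^{n+1}\leq2\rho^{\vartheta n}.
\]

Let $\rho^n\leq r<\rho^{n+1}$. Put $f=\chi(\rho^{-n}\Psi_n)$, where $\chi\geq0$ is smooth, supported in $B(0,\frac12)$ and equal to $1$ on $B(0,\frac14)$. Then $f$ is supported in $B(0,\rho^n)$, where $v^k=0$ for $k>n$. Hence
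\[v\cdot\nabla f=0,\qquad\int f\geq cr^d,\qquad\int|\nabla f|^2\leq Cr^{d-2+\vartheta}.\]
The function $u(x)=\E_x[\tau_{B(0,r)}]$ solves $-\kappa\Delta u-v\cdot\nabla u=1$ in $B(0,r)$, with zero boundary values. Testing this equation with $f$ and with $u$ gives $\int f=\kappa\int\nabla f\cdot\nabla u$ and $\int u=\kappa\int|\nabla u|^2$. By the Cauchy--Schwarz inequality,
\[
\int_{B(0,r)}u\geq\frac{(\int f)^2}{\kappa\int|\nabla f|^2}\geq c\,r^{d+2-\vartheta}.\qedhere
\]
\end{proof}

\end{document}
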